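\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage{algpseudocode}
\algtext*{EndIf}
\algtext*{EndFor}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\find}{\mathrm{find}}
\newcommand{\batch}{\mathrm{batch}}
\newcommand{\excess}{\mathrm{excess}}
\newcommand{\bfT}{\mathbf{T}}
\newcommand{\ceil}[1]{\lceil#1\rceil}

\begin{document}
\title{On Approximating Telephone Broadcast in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In the Telephone Multicast problem we are given an undirected $n$-vertex graph, a root $r$ that holds a message, and $k$ terminals. In each round, every informed vertex may pass the message to one neighbor, and the goal is to inform all terminals in as few rounds as possible. Telephone Broadcast is the case in which every vertex must be informed. For two decades the best polynomial-time approximation ratio for both problems has been the $O(\log k/\log\log k)$ of Elkin and Kortsarz.

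In this paper we lower the exponent of the logarithm from $1$ to $1/2$. We give a randomized polynomial-time algorithm with ratio $(\log k)^{1/2+o(1)}\log\log n$, and hence a $(\log n)^{1/2+o(1)}$-approximation for broadcast in general graphs.

The algorithm rests on a recursive greedy procedure that controls vertex degrees and, using the fact that the graph is undirected, runs in polynomial time. It also uses a second result: polylogarithmically many schedules, each of length at most $X\geq\opt$, can be merged into one schedule of length $X\cdot(\log k)^{o(1)}$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

Degree constraints arise in network design because a node can forward a message to only a few neighbors at a time. When degrees and costs are the only concerns, spanning trees are well understood \cite{FR94,SL15}. For directed Steiner trees, Guo, Kortsarz, Laekhanukit, Li, Vaz and Xian \cite{GKLLVX} obtained a polylogarithmic bicriteria approximation in quasi-polynomial time. The time needed to spread a message, however, depends on the degrees and the depth of the tree together.

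The classical problem that measures this time is \emph{Telephone Multicast}. We are given a connected undirected graph $G=(V,E)$ on $n$ vertices, a root $r$, and a set $K\subseteq V\setminus\{r\}$ of $k$ terminals. Initially only $r$ is informed. In each round, every informed vertex may call one neighbor, which becomes informed. We look for a shortest schedule that informs all of $K$, and denote its length by $\opt$. The case $K=V\setminus\{r\}$ is \emph{Telephone Broadcast}, also called Minimum Broadcast Time.

Kortsarz and Peleg \cite{KP95} computed broadcast schedules of length $O(\opt+\sqrt n)$. Ravi \cite{Ravi94} related the problem to trees of small degree and diameter, and obtained the ratio $O(\log^2n/\log\log n)$. Bar-Noy, Guha, Naor and Schieber \cite{BGNS00} improved this to $O(\log k)$. Elkin and Kortsarz \cite{EK06} then reached $O(1+\log k/\log\opt)$, which is $O(\log k/\log\log k)$. Recent papers still list this as the best ratio for general graphs \cite{HKR,BFV26,KS26}. It is NP-hard to achieve the ratio $3-\epsilon$ \cite{EK05}.

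The logarithmic algorithms share a barrier. They spend $\Theta(\opt)$ rounds to collect the remaining terminals into small groups, keep one terminal of each group, and repeat. The groups have size about $\opt$ at best, and $\opt$ may be as small as $\log k$. To form much larger groups, one has to find low-degree trees with many levels of branching whose internal vertices are unknown. The tools for this task come from directed Steiner tree \cite{CCCDGGL,GKLLVX,KS26}, and they take time $n^{\Theta(h)}$ for $h$ levels.

We show that in an undirected graph such trees can be found in polynomial time, if their depth may grow by a factor of about $h$. Taking $h$ close to $\sqrt{\log k}$ leads to our ratio.

\subsection{Our Results}
\label{sec:results}

Our main result is the following.

\begin{theorem}
\label{thm:main}
There is a randomized polynomial-time algorithm for Telephone Multicast in undirected graphs that, with high probability, outputs a schedule of length at most
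\[
\sqrt{\log k}\cdot 2^{O(\sqrt{\log\log k\cdot\log\log\log k})}\cdot\log\log n\cdot\opt .
\]
In particular, Telephone Broadcast has a polynomial-time $(\log n)^{1/2+o(1)}$-approximation.
\end{theorem}

\paragraph{Remark} The same ratio follows for gossiping, where each vertex has its own message and a call exchanges everything the two parties know: one runs a broadcast schedule backwards and then forwards \cite{Ravi94}. We have not optimized the lower-order factors, and we do not know whether the exponent $1/2$ is best possible in polynomial time.\medskip

The core of our algorithm informs only a constant fraction of the terminals. Running $\log k$ such schedules one after another would cancel the improvement. Our second result avoids this loss. A schedule \emph{from} a set $A$ is one in which all of $A$ is informed at the start.

\begin{theorem}
\label{thm:merge}
Let $r\in A\subseteq V$ and $X\geq\opt$. Suppose we are given $m\leq(\log k)^{O(1)}$ schedules from $A$, each of length at most $X$. In randomized polynomial time we can compute one schedule from $A$, of length $X\cdot2^{O(\sqrt{\log\log k\cdot\log\log\log k})}$, that informs every terminal informed by at least one of them.
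\end{theorem}

The condition $X\geq\opt$ is necessary, as a star with $m$ leaves shows.

\subsection{Our Techniques}
\label{sec:techniques}

We ignore lower-order factors in this overview. An optimum schedule can be rearranged into $\log k$ levels, each consisting of paths of length and congestion $\lambda=\opt/\log k$. We group the levels into $\sqrt{\log k}$ windows of $h=\sqrt{\log k}$ levels and treat the windows from the bottom up. In each phase we partition the remaining terminals into clusters and keep one random terminal of each cluster. A cluster imitates a subtree of the current window and reaches its terminals by long paths that do not branch. Each phase will cost about $\opt$ rounds.

We find clusters by recursive greedy \cite{CCCDGGL,CP05}. The usual procedure guesses the root of every subtree, which costs a factor $n$ per level. We guess only a set of small diameter that contains the leaves of the subtree. These sets come from a sparse cover \cite{AP90} built by Seymour's ball growing \cite{Sey95}. The sum of their squared sizes at most doubles per level, so the recursion has polynomial size. The subtrees found in one set need not have a common parent, but they are close to each other and can be joined by paths of length about $h\lambda$. A cluster therefore has depth $h^2\lambda=\opt$.

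Since each level now takes $h\lambda$ rounds, we can also afford $h$ times the congestion of the optimum. This makes the total loss over $h$ levels a constant. Spending extra degree to gain coverage is an idea that also appears in \cite{GKLLVX}, for group Steiner tree on trees. We enforce the congestion bound by exponential vertex prices, as in online routing \cite{AAP93} and in the directed multicast algorithm of \cite{KS26}. Subtrees can differ greatly in size, so we allow small ones to be dropped afterwards, in the spirit of free disposal \cite{FKMMP09}.

To merge schedules, we look at the vertices that many schedules use at the same time. Each such vertex can be reached by a short flow that respects the degrees fractionally, namely the average of those schedules. This lets us inform these vertices recursively, along a dyadic partition of time. A variant of the algorithm of \cite{EK06} then carries the message one edge past them, after which the schedules overlap less.

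\section{Preliminaries}
\label{sec:prelim}

\subsection{Notations and Assumptions}

Logarithms are to base $2$. Paths are simple, and the length of a path is its number of edges. The \emph{congestion} of a multiset of paths is the largest number of them that contain one vertex. We allow calls to vertices that are already informed, since such calls can be deleted. Let
\[
L=\ceil{\log(k+1)},\qquad \gamma=4\ceil{\log\log 2n}.
\]
The informed set at most doubles in each round, so $L\leq\opt\leq n$. We assume $L\geq16$, since otherwise shortest paths give a constant ratio. We write $\kappa=2^{O(\sqrt{\log L\log\log L})}$ for the factor in Theorem~\ref{thm:merge}.

We use two published results.

\begin{fact}[\cite{LMR94,LMR99}]
\label{fact:lmr}
Given paths of length at most $D$ and congestion at most $C$ whose first vertices are informed, we can compute in expected polynomial time a schedule of length $O(C+D)$ that informs all their vertices.
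\end{fact}

The original theorem schedules packets so that each arc carries one packet per step. To get the form above, split each vertex $v$ into an arc. Whenever a packet crosses this arc, let $v$ call the next vertex on the path of that packet.

\begin{fact}[\cite{KLRTVV87}]
\label{fact:round}
Suppose we are given several probability distributions over paths of length at most $D$, where $D\geq1$, such that the total expected number of paths through each vertex is at most $1$. In polynomial time we can select one path from the support of each distribution so that the congestion is $O(D)$.
\end{fact}

\subsection{Removing Congestion}

\begin{definition}[Feasible Sets]
A set $Y\subseteq V$ is \emph{$D$-feasible from $A$} if there are capacities $c(u,v)\geq0$ on the ordered pairs of adjacent vertices, with $\sum_vc(u,v)\leq D$ for all $u$, such that the following holds. For every $y\in Y$ there is a distribution over paths of length at most $D$ from $A$ to $y$ that traverses each $(u,v)$ with probability at most $c(u,v)$.
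\end{definition}

Feasibility is preserved when $A$ or $D$ grows and when $Y$ shrinks. The tree of an optimum schedule shows that $K$ is $\opt$-feasible from $\{r\}$. The next lemma adapts the packing algorithm of \cite{EK06}. We prove it in Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lemma:congestion}
Let $D\geq2$ be an integer and let $Y$ be $D$-feasible from $A$. Suppose we are given a path of length at most $D$ from $A$ to each vertex of $Y$, and these paths have congestion at most $C$. Then we can compute in expected polynomial time a schedule from $A$ of length $O(D(1+\log_DC))$ that informs $Y$.
\end{lemma}

\subsection{Partitioning a Schedule into Cells}

The \emph{forest} of a schedule from $A$ has its roots in $A$, and the parent of any other vertex is the vertex that first informed it. We delete all vertices whose subtree contains no terminal. The following is a variant of the heavy-path decomposition.

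\begin{lemma}
\label{lemma:cells}
Consider the forest of a schedule of length at most $X$, and an integer $\lambda\geq2$. We can give each non-root vertex an integer \emph{index} between $1$ and $\ceil{X/\lambda}+\log_\lambda k$, non-decreasing along downward paths, with the following properties. Here a \emph{cell} is a connected component of the vertices of one index.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Each vertex has at most $2\lambda$ children of any given index.
\item The vertices of a cell are informed within $\lambda$ consecutive rounds. Hence a downward path has at most $\lambda$ vertices of any given index.
\item A cell is a disjoint union of at most $\lambda$ downward paths. Hence it has at most $\lambda^2$ vertices.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau(v)$ be the round in which $v$ is informed, and let $n_v$ be the number of terminals in its subtree. Let $d(v)$ count the edges above $v$ along which $\lfloor\log_\lambda n_{(\cdot)}\rfloor$ decreases. Give $v$ the index $\ceil{\tau(v)/\lambda}+d(v)$. Both summands are non-decreasing along downward paths, so both are constant on a cell. This gives (b).

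Among the children of one vertex, $d$ takes at most two values and the values of $\tau$ are distinct. This gives (a).

For each cell there is an integer $a$ such that $\lambda^a\leq n_v<\lambda^{a+1}$ for all its vertices $v$. The leaves of the cell have disjoint subtrees, so there are fewer than $\lambda$ of them. This gives (c).
\end{proof}

\subsection{Partial Schedules}

We try every $T\in[L,n]$ with a polynomial time limit and output the shortest valid schedule found. So we may assume that we know $T=\opt$. Lemma~\ref{lemma:congestion}, applied to shortest paths from $r$, gives a schedule of length $O(T(1+L/\log T))$. This proves Theorem~\ref{thm:main} if $\log T>\sqrt L$ or $\gamma>L$. Outside Section~\ref{sec:merge} we therefore assume
\[
\log T\leq\sqrt L\qquad\text{and}\qquad\gamma\leq L\leq T.
\]

\begin{theorem}[Main Theorem for Partial Schedules]
\label{thm:partial}
Given $K'\subseteq K$, we can compute in expected polynomial time a schedule from $\{r\}$ of length $O(\sqrt L\log L\cdot\kappa\gamma T)$ that informs at least $|K'|/4$ terminals of $K'$.
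\end{theorem}

Together with Theorem~\ref{thm:merge}, this implies our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with $K'=K$. Apply Theorem~\ref{thm:partial}, remove the informed terminals from $K'$, and repeat. This produces $O(L)$ schedules from $\{r\}$ that together inform $K$. Theorem~\ref{thm:merge} merges them into a schedule of length $O(\sqrt L\log L\cdot\kappa^2\gamma T)$, which is the claimed bound. Independent repetitions turn the expected running time into a bound that holds with high probability.
\end{proof}

\paragraph{Organization} Section~\ref{sec:levels} arranges the optimum schedule into levels. Section~\ref{sec:clusters} shows how to find clusters, and Section~\ref{sec:phases} uses them to prove Theorem~\ref{thm:partial}. Section~\ref{sec:merge} proves Theorem~\ref{thm:merge} and does not depend on Sections~\ref{sec:levels} to~\ref{sec:phases}.

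\section{The Level Tree of the Optimum Schedule}
\label{sec:levels}

Until the end of Section~\ref{sec:phases} we fix
\[
h=\left\lceil\frac{\sqrt L}{\log T}\right\rceil,\qquad
\lambda=\left\lceil\frac{T\log T}{L}\right\rceil,\qquad
p=\left\lceil\frac{3(\ceil{T/\lambda}+\log_\lambda k)}{h}\right\rceil .
\]
In the first two definitions, rounding up at most doubles the value. Also $\lambda\geq\max\{2,T/L\}$, so $\log T/\log\lambda\leq1+\log L$. Hence
\begin{equation}
\label{eq:parameters}
h\log T\leq2\sqrt L,\qquad h^2\lambda\log T\leq8T,\qquad p=O(\sqrt L\log L).
\end{equation}

The rest of this section is used only in the analysis. Let $F^*$ be the tree of an optimum schedule. Apply Lemma~\ref{lemma:cells} to it, and partition each cell into downward paths as in part (c). The root $r$ gets \emph{step} $0$. A vertex $v$ of index $j$ gets a step and a \emph{sender} as follows.
\begin{itemize}[itemsep=0pt]
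\item If $v$ is the top of its cell, its step is $3j-2$ and its sender is its parent.
\item Otherwise, if $v$ is the top of its path, its step is $3j-1$ and its sender is the top of its cell.
\item Otherwise, its step is $3j$ and its sender is the top of its path.
\end{itemize}
The sender of $v$ is an ancestor of $v$ with a smaller step, and all steps are at most $ph$. The \emph{route} of $v$ is the path in $F^*$ from its sender to $v$. It has length at most $\lambda$.

\begin{definition}[Level Tree]
The level tree $\bfT$ has a \emph{node} $(v,s)$ at \emph{level} $s$, for $0\leq s\leq ph$, whenever $v$ has step at most $s$. For $s<ph$, the children of $(v,s)$ are $(v,s+1)$ and all $(u,s+1)$ such that $u$ has sender $v$ and step $s+1$.

A terminal $t$ is \emph{below} a node $x$ if $(t,ph)$ is a descendant of $x$. The \emph{footprint} $F_x$ of $x=(v,s)$ is the union of the vertex sets of the paths in $F^*$ from $v$ to $u$, over all descendants $(u,s')$ of $x$. Every node counts as its own descendant.
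\end{definition}

\begin{lemma}
\label{lemma:levels}
The level tree has the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Every node has at most $3\lambda$ children.
\item If $(u,s')$ is a descendant of $(v,s)$, then the path from $v$ to $u$ in $F^*$ has length at most $\min\{T,(s'-s)\lambda\}$.
\item Every vertex lies in the footprints of at most $4$ nodes of each level.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:cells}, a vertex is the sender of at most $2\lambda$ vertices of each step, which gives (a). The path in (b) is a downward path of $F^*$ made of at most $s'-s$ routes.

For (c), fix a vertex $z$ and a level $s$. The sender of any route through $z$ is one of four vertices: $z$, its parent, the top of its cell, or the top of its path. So if $x$ has level $s$ and $z\in F_x$, then $x$ has a descendant $(y,s')$ with $y$ among these four. For a fixed $y$, all nodes $(y,s')$ with $s'\geq s$ have the same ancestor at level $s$.
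\end{proof}

\section{Finding Clusters using Recursive Greedy}
\label{sec:clusters}

Let $\mu=240L^2$. For $H\subseteq K$ and a node $x$, let $H_x$ be the set of terminals of $H$ below $x$. We call $H$ \emph{sparse at level $s$} if $|H_x|\leq\mu$ for all nodes $x$ of level $s$. We also define
\[
\excess(H,s,\sigma)=\sum_{x\text{ of level }s}\max\{0,|H_x|-12\sigma\}.
\]
The goal of this section is the following theorem.

\begin{theorem}
\label{thm:batch}
There is a polynomial-time procedure $\batch(Z,\sigma)$ that, given $Z\subseteq K$ and $\sigma\geq2$, returns a family $\mathcal Q$ of disjoint subsets of $Z$, each of size at least $\sigma/2$, with the following properties.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item Given any subfamily of $\mathcal Q$ and one representative from each of its sets, we can compute $\mu^2$ schedules from the set of representatives, each of length $O(\gamma T)$, that together inform all sets of the subfamily.
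\item If $1\leq q\leq p$ and $H\subseteq Z$ is sparse at level $qh$, then $\excess(H,(q-1)h,\sigma)\leq12\sum_{Q\in\mathcal Q}|Q|$.
\end{enumerate}
\end{theorem}

\subsection{Covers}

The next lemma is what keeps the recursion small. Its proof, by the ball growing of \cite{Sey95}, is in Appendix~\ref{sec:appendix}.

\begin{lemma}
\label{lemma:cover}
Let $C$ be a metric space with at most $n$ points and let $d>0$. In polynomial time we can compute a \emph{$d$-cover} of $C$: a family $\mathcal C$ of non-empty subsets of diameter at most $\gamma d/2$, such that every non-empty subset of diameter at most $d$ is contained in one of them, and $\sum_{C'\in\mathcal C}|C'|^2\leq2|C|^2$.
\end{lemma}

\subsection{Clusters and States}

We call the elements of $Z$ \emph{tokens}. Let
\[
\ell=3h\lambda,\qquad b=576\,h\lambda\gamma .
\]

\begin{definition}[Cluster]
A cluster of height $0$ has a root vertex and a set of tokens. Each token is joined to the root by a path of length at most $T$, called its \emph{leg}, which has a \emph{color} in $\{1,\dots,\mu\}$.

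A cluster of height $j\geq1$ has a root vertex and at most $b$ children, which are clusters of height $j-1$ with disjoint token sets. Its root is joined to the root of each child by a path, called a \emph{link of height $j$}. There is no link if the two roots coincide.

The size $|Q|$ of a cluster $Q$ is its total number of tokens.
\end{definition}

\begin{definition}[State]
A state consists of a set of \emph{free} tokens, an integer $\load_c(z)$ for each color $c$ and vertex $z$, and a \emph{price} $\pi_j(z)\geq0$ for each $j\in\{1,\dots,h\}$ and vertex $z$. In the initial state all tokens are free and all loads and prices are $0$.
\end{definition}

We extend loads and prices to vertex sets and paths by summation. A leg of color $c$ is \emph{available} if it ends at a free token and all its vertices have $\load_c(z)\leq T$. \emph{Taking} the leg makes its token non-free and adds $1$ to $\load_c(z)$ for each of its vertices. Breadth-first search finds an available leg from a given vertex if there is one.

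Given $j$ and $\theta>0$, we give each vertex $z$ the cost $1+\ell\pi_j(z)/\theta$. For $u\neq v$, let $\delta_{j,\theta}(u,v)$ be the least total cost of the vertices of a path from $u$ to $v$. With $\delta_{j,\theta}(u,u)=0$, this is a metric on $V$.

\subsection{The Recursive Procedure}

Algorithm~\ref{alg:find} takes a non-empty set $C\subseteq V$, a height $j$ and a state $\Sigma$. It returns a cluster of height $j$, which is empty or has its root in $C$, together with a new state. Links and legs may leave $C$.

\begin{algorithm}[ht]
\caption{$\find(C,j,\Sigma)$}
\label{alg:find}
\begin{algorithmic}[1]
\If{$j=0$}
 \For{every $v\in C$}
  \State starting from $\Sigma$, take available legs from $v$ until none is left
  \State record the resulting cluster and state as a candidate
 \EndFor
\Else
 \For{every $\theta\in\{1,2,4,\dots,2^{L-1}\}$ and every $C'$ in a $2\ell$-cover of $(C,\delta_{j,\theta})$}
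  \State $\Sigma'\gets\Sigma$, and start an empty list of children
  \For{at most $b$ iterations}
   \State $(Q',\Sigma'')\gets\find(C',j-1,\Sigma')$
   \State \textbf{if} $|Q'|<\theta$ \textbf{then} leave this loop; \textbf{else} add $Q'$ to the list and set $\Sigma'\gets\Sigma''$
  \EndFor
  \If{the list is not empty}
   \State form a cluster $Q$ with these children, rooted at the root of the first child
   \State use cheapest paths under $\delta_{j,\theta}$ as the new links
   \State update $\pi_j$ in $\Sigma'$ by rule \eqref{eq:update}, and record $(Q,\Sigma')$ as a candidate
  \EndIf
 \EndFor
\EndIf
\State \Return a candidate of largest size, or the empty cluster and $\Sigma$ if there is none
\end{algorithmic}
\end{algorithm}

It remains to give the update rule. The \emph{rate} of the new links of $Q$ is the average size $\rho$ of the children of $Q$. Thus $\rho\geq\theta$, and every child has size at most $b\rho$. If $a_z\leq b$ of the new links contain $z$, we set
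\begin{equation}
\label{eq:update}
\pi_j(z)\gets\pi_j(z)+\frac{a_z}{b}\Big(\pi_j(z)+\frac\rho\ell\Big).
\end{equation}
The recursive calls do not change $\pi_j$, and the roots of all children lie in $C'$. So each new link $P$ has cost at most $\gamma\ell$. It therefore has at most $\gamma\ell$ vertices, and just before the update it satisfies
\begin{equation}
\label{eq:link}
\sum_{z\in P}\Big(\pi_j(z)+\frac\rho\ell\Big)\leq\frac\rho\ell\sum_{z\in P}\Big(1+\frac{\ell\pi_j(z)}{\theta}\Big)\leq\gamma\rho.
\end{equation}

\begin{claim}
\label{claim:prices}
If $\find$ returns a cluster $Q$, then for every $j$ the total price $\pi_j(V)$ grows by at most $\gamma|Q|/b$.
\end{claim}

\begin{proof}
The returned state contains exactly the updates made for $Q$ and its sub-clusters. By \eqref{eq:link}, a sub-cluster $Q'$ of height $j$ with $a$ children adds at most $a\gamma\rho/b=\gamma|Q'|/b$. The sub-clusters of height $j$ have disjoint token sets.
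\end{proof}

\begin{claim}
\label{claim:time}
The call $\find(V,h,\Sigma)$ takes polynomial time.
\end{claim}

\begin{proof}
Give a call on the set $C$ the weight $|C|^2$. By Lemma~\ref{lemma:cover}, the calls it makes directly have total weight at most $2Lb|C|^2$. So there are at most $(h+1)(2Lb)^hn^2$ calls in all. Since $Lb=T^{O(1)}$, \eqref{eq:parameters} bounds this by $2^{O(\sqrt L)}n^2$. Each call does polynomial work. Every state that we use results from at most $hk$ price updates, so prices have polynomial bit length.
\end{proof}

\subsection{Comparison with the Level Tree}

Fix $q$ and a set $H\subseteq Z$ that is sparse at level $qh$. For $0\leq j\leq h$, we say that a node of level $qh-j$ has \emph{height} $j$. For such a node $x$, let $C_x$ be the set of vertices $v$ for which $(v,qh)$ is a descendant of $x$.

Let $x=(v,qh)$ have height $0$. Assign distinct colors $c(t)$ to the tokens $t\in H_x$, and let $P_t\subseteq F_x$ be the path from $v$ to $t$ in $F^*$. For a given state, define the \emph{potential}
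\[
\Psi_x=\sum_{t\in H_x}\Big(\mathbf 1[t\text{ is free}]-\frac{\load_{c(t)}(P_t)}{T+1}\Big).
\]
For a node $x$ of height $j\geq1$, define
\[
\Psi_x=\sum_{y\text{ child of }x}\Psi_y-144\lambda\cdot\pi_j(F_x).
\]
In the initial state $\Psi_x=|H_x|$. Taking legs and raising prices never increases a potential.

\begin{lemma}
\label{lemma:damage}
If $\find$ returns a cluster $Q$, then the total potential of any set of nodes of equal height decreases by at most $6|Q|$.
\end{lemma}

\begin{proof}
The indicator terms lose at most $|Q|$. A leg raises at most $T+1$ loads by $1$. By Lemma~\ref{lemma:levels}(c), each value $\load_c(z)$ occurs in at most $4$ terms. So the load terms lose at most $4|Q|$. By Claim~\ref{claim:prices} and Lemma~\ref{lemma:levels}(c), the price terms lose at most $h\cdot4\cdot144\lambda\cdot\gamma|Q|/b=|Q|$.
\end{proof}

The key point of the next lemma is that its constant does not depend on the height.

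\begin{lemma}
\label{lemma:greedy}
Let $x$ have height $j$ and suppose $C_x\subseteq C$. Then $\find(C,j,\Sigma)$ returns a cluster of size at least $\Psi_x/12$, where $\Psi_x$ is evaluated in $\Sigma$.
\end{lemma}

\begin{proof}
We use induction on $j$ and may assume $\Psi_x>0$.

Let $j=0$ and $x=(v,qh)$. When no leg from $v$ is available, each $t\in H_x$ is non-free or has a vertex of load $T+1$ in color $c(t)$ on $P_t$. The potential of $x$ is then at most $0$. Each leg lowered it by at most $5$, so the candidate at $v$ has size at least $\Psi_x/5$.

Now let $j\geq1$. Let $\Psi\geq\Psi_x$ be the total potential of the children of $x$ in $\Sigma$, and note that $\Psi\leq k$. Let $\theta$ be the largest power of $2$ that is at most $\max\{1,\Psi/(72\lambda)\}$. Since $\Psi_x>0$, we have
\[
\pi_j(F_x)<\frac{\Psi}{144\lambda}<\theta .
\]
By Lemma~\ref{lemma:levels}(b), any two vertices of $C_x$ are joined inside $F_x$ by a path with at most $2h\lambda+1\leq\ell$ vertices. Its cost is at most $\ell+\ell\pi_j(F_x)/\theta\leq2\ell$. Hence some set $C'$ of the cover contains $C_x$. Consider the iteration for this $\theta$ and this $C'$.

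If the list reaches $b$ children, their total size is at least $b\theta\geq\Psi$. Otherwise the last recursive call returned a cluster of size at most $\theta-1$. Every child $y$ of $x$ has $C_y\subseteq C'$, so by induction $\Psi_y\leq12(\theta-1)$ in the state of that call. By Lemma~\ref{lemma:levels}(a), the total potential of the children has then fallen to at most $36\lambda(\theta-1)\leq\Psi/2$. By Lemma~\ref{lemma:damage}, the clusters in the list have total size at least $\Psi/12$.
\end{proof}

\subsection{Dropping Overpriced Links}

We now define $\batch(Z,\sigma)$. Start from the initial state and call $\find(V,h,\cdot)$ repeatedly. As long as the returned cluster has size at least $\sigma$, accept it and continue from the returned state. Let $W$ be the total size of the accepted clusters, and let $\pi_j^*$ be the prices after the last of them.

Set $\Gamma=12\gamma^2\ell bh=T^{O(1)}$. A link of height $j$ and rate $\rho$ is \emph{overpriced at} one of its vertices $z$ if $\pi_j^*(z)>\Gamma\rho$. A token is \emph{lost} if some link between it and the root of its accepted cluster is overpriced at some vertex. We discard the accepted clusters in which more than half of the tokens are lost. For each other accepted cluster, we output the set of its tokens that are not lost.

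\begin{lemma}
\label{lemma:drop}
At most $W/4$ tokens are lost. For each $j$, the links of height $j$ that are nowhere overpriced have congestion at most $b\log(\Gamma\ell+1)$.
\end{lemma}

\begin{proof}
Fix $j$ and a vertex $z$ on some link of height $j$. Write $\pi=\pi_j(z)$ for its current price and $\pi^*=\pi_j^*(z)>0$ for its final price.

By \eqref{eq:update} and \eqref{eq:link}, just after the update for a link of rate $\rho$ through $z$ we have $\pi\leq2\gamma\rho$. So just after the last link that is overpriced at $z$, we have $\pi\leq2\gamma\pi^*/\Gamma$. A link of rate $\rho$ adds at least $\rho/(\ell b)$ to $\pi$ and leads to at most $b\rho$ tokens. Hence the links overpriced at $z$ lead to at most $2\gamma\ell b^2\pi^*/\Gamma$ tokens. By Claim~\ref{claim:prices}, the final prices of all heights sum to at most $h\gamma W/b$. So at most $2\gamma^2\ell bhW/\Gamma\leq W/4$ tokens are lost.

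A link through $z$ that is not overpriced has $\rho\geq\pi^*/\Gamma$. An update that involves $a\leq b$ such links multiplies $\pi+\pi^*/(\Gamma\ell)$ by at least $1+a/b\geq2^{a/b}$. Over the whole run this quantity grows by the factor $\Gamma\ell+1$, which gives the congestion bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
At most $k$ clusters are accepted, so the running time is polynomial by Claim~\ref{claim:time}. The output sets are disjoint and have size at least $\sigma/2$.

For (a), we build one schedule for each pair of colors $(c,c')$. It serves the clusters of the subfamily whose representative has a leg of color $c$. First it sends the message backwards along these legs, and then backwards along links of heights $1,\dots,h$ to the roots of the clusters. Next it sends the message forwards along the links of heights $h,\dots,1$ that lead to output tokens, and finally along the legs of color $c'$ of these tokens. Every token of the subfamily is informed for some pair of colors.

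Legs of one color have length at most $T$ and congestion at most $T+1$. The links used at one height have length at most $\gamma\ell$ and, by Lemma~\ref{lemma:drop}, congestion $O(b\log T)$. By Fact~\ref{fact:lmr} and \eqref{eq:parameters}, the schedule has length
\[
O\big(T+h(\gamma\ell+b\log T)\big)=O(T+\gamma h^2\lambda\log T)=O(\gamma T).
\]

For (b), the last call returned a cluster of size less than $\sigma$. By Lemma~\ref{lemma:greedy}, every node $x$ of height $h$ had $\Psi_x<12\sigma$ at that time. Its potential has thus decreased by at least $\max\{0,|H_x|-12\sigma\}$. Lemma~\ref{lemma:damage} gives $\excess(H,(q-1)h,\sigma)\leq6W$. The number of accepted tokens missing from the output is at most twice the number of lost tokens. So the output contains at least $W/2$ tokens, and (b) follows.
\end{proof}

\section{From Clusters to a Partial Schedule}
\label{sec:phases}

In this section we prove Theorem~\ref{thm:partial}. Let $k'=|K'|$ and $M=100Lp$.

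\subsection{The Algorithm}

We maintain a set of tokens with positive integer weights that sum to $k'$. Initially the tokens are $K_p=K'$, each of weight $1$. For $q=p,p-1,\dots,1$, phase $q$ computes $K_{q-1}$ from $K_q$ as follows.
\begin{enumerate}[itemsep=0pt]
\item Split $K_q$ into $L$ \emph{classes}. For $0\leq e<L$, class $e$ contains the tokens with weight in $[2^e,2^{e+1})$.
\item Treat each class separately, starting with $Z$ equal to the class. For $\sigma=2^L,2^{L-1},\dots,2$, repeat the following $M$ times: call $\batch(Z,\sigma)$, declare each returned set a \emph{group}, and remove these sets from $Z$. Each token left at the end forms a group by itself.
\item Independently in each group, choose a representative with probability proportional to its weight. The representatives form $K_{q-1}$, and each receives the total weight of its group.
\end{enumerate}

We then build the schedule in the opposite order. \emph{Select} the $\mu$ heaviest tokens of $K_0$, or all of them if there are fewer. For $q=1,\dots,p$, select the tokens of $K_q$ whose representative is a selected token of $K_{q-1}$. The total selected weight is the same for every $q$. In $K_p$ it equals the number of selected terminals.

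Since $\mu=T^{O(1)}$, Lemma~\ref{lemma:congestion} applied to shortest paths informs the selected tokens of $K_0$ in $O(T)$ rounds. Suppose the selected tokens of $K_{q-1}$ are informed. Phase $q$ made at most $L^2M$ calls to $\batch$. By Theorem~\ref{thm:batch}(a), we obtain at most $L^2M\mu^2=L^{O(1)}$ schedules of length $O(\gamma T)$ from the informed set that together inform the selected tokens of $K_q$. Theorem~\ref{thm:merge} merges them into a schedule of length $O(\kappa\gamma T)$. By \eqref{eq:parameters}, the total length is $O(p\kappa\gamma T)=O(\sqrt L\log L\cdot\kappa\gamma T)$.

\subsection{Analysis of the Selected Weight}

\begin{lemma}
\label{lemma:weight}
The expected weight of the selected tokens of $K_0$ is at least $k'/2$.
\end{lemma}

\begin{proof}
We define sets $H_q\subseteq K_q$ such that $H_q$ is sparse at level $qh$. A node of level $ph$ has at most one terminal below it, so we can take $H_p=K'$.

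Condition on everything before phase $q$, and call the tokens of $H_q$ \emph{good}. Consider a class $e$ with $k_e$ tokens, and one value of $\sigma$. Let $H$ denote the current set of good tokens in $Z$. During the $M$ calls, $\excess(H,(q-1)h,\sigma)$ does not increase, and the calls remove at most $k_e$ tokens in total. By Theorem~\ref{thm:batch}(b), the excess is at most $12k_e/M$ after the last call. We take the label ``good'' away from at most this many tokens of $Z$, so that each node of level $(q-1)h$ has at most $12\sigma$ good tokens of $Z$ below it.

These tokens carry at most a $24/M$ fraction of the weight of their class. Over all $e$ and $\sigma$, the weight that stops being good is at most $24Lk'/M\leq k'/(4p)$. All of this is determined before the representatives are chosen.

Fix a node $x$ of level $(q-1)h$. When a class starts the value $\sigma$, at most $24\sigma$ good tokens of $Z$ are below $x$. A token placed in a group at this value becomes the representative with probability at most $2^{e+1}/(2^e\sigma/2)=4/\sigma$. At the end, at most $24$ good tokens of the class below $x$ are left over. So the expected number of good representatives below $x$ is at most $L(96L+24)\leq\mu/2$. This number is a sum of independent $0/1$ variables, one for each group. By the Chernoff bound it exceeds $\mu$ with probability at most $\exp(-\mu/6)=\exp(-40L^2)$.

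Let $H_{q-1}$ be the set of good representatives if this set is sparse at level $(q-1)h$, and let it be empty otherwise. At most $k$ nodes of that level have a terminal below them, so the second case has probability at most $k\exp(-40L^2)\leq1/(4p)$. The expected new weight of the good representatives equals the old weight of the good tokens. Hence the expected weight of $H_{q-1}$ is at least the weight of $H_q$ minus $k'/(2p)$.

It follows that $H_0$ has expected weight at least $k'/2$. Level $0$ has only the node $(r,0)$, so $|H_0|\leq\mu$. The selected tokens therefore weigh at least as much as $H_0$.
\end{proof}

The selected weight is at most $k'$, so by Lemma~\ref{lemma:weight} it is at least $k'/4$ with probability at least $1/3$. We repeat the algorithm until this happens. This completes the proof of Theorem~\ref{thm:partial}.

\section{Merging Schedules}
\label{sec:merge}

In this section we prove Theorem~\ref{thm:merge}. We now let $\lambda=2\ceil{X/L}$, and let $S$ be the least power of $2$ that is at least $2L$. Since $X\geq L$, we have $X\leq\lambda S=O(X)$.

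Apply Lemma~\ref{lemma:cells} to the forest of each of the $m$ schedules. The index of an edge is the index of its lower end, and lies in $\{1,\dots,S\}$. The \emph{dyadic intervals} are those obtained from $\{1,\dots,S\}$ by repeated halving. Each index lies in $g=\log S+1$ of them. For a dyadic interval $I$, let
\[
D(I)=2gB\lambda|I|,\qquad\text{where }B=2^{\ceil{\sqrt{\log L\log\log L}}}.
\]

\subsection{Trails and Jobs}

We construct the merged schedule from its first round onwards. ``Informed'' refers to the part constructed so far.

A \emph{trail} is a downward path with at least one edge in a specified forest. Its last vertex is its \emph{target}. The edges that have the same index as its last edge form its \emph{end}, and the earlier edges form its \emph{body}.

\begin{definition}[Job]
A job on a dyadic interval $I$ is a family of trails with distinct targets such that all trails start at informed vertices, all their edge indices lie in $I$, and the set of targets is $D(I)$-feasible from the informed set.

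A forest \emph{uses} a pair $(u,j)$ if one of its trails in the job has a body edge of index $j$ leaving $u$. The \emph{multiplicity} of the job is the largest number of forests that use one pair.
\end{definition}

By Lemma~\ref{lemma:cells}(b), the trails of a job have length at most $\lambda|I|\leq D(I)$. To \emph{trim} a job, we delete the trails whose target is informed, and shorten every other trail so that it starts at its last informed vertex. The result is again a job, and it has no new body edges.

\begin{lemma}
\label{lemma:first-edge}
Given a job on $I$, we can extend the schedule by $O(D(I)\log(mS))$ rounds so that, after trimming, every trail has been deleted or has lost its first edge.
\end{lemma}

\begin{proof}
Trim the job, and choose a maximal subfamily of trails that are pairwise disjoint apart from their first vertices. By Lemma~\ref{lemma:cells}(a), a vertex has at most $2\lambda Sm$ children in all forests together. So the chosen trails have congestion at most $2\lambda Sm$. As $D(I)\geq\lambda$, Lemma~\ref{lemma:congestion} informs their targets in $O(D(I)\log(mS))$ rounds. In $D(I)$ further rounds we pass the message backwards along the chosen trails. By maximality, every trail now contains an informed vertex other than its first one.
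\end{proof}

\subsection{Reducing the Multiplicity}

\begin{lemma}
\label{lemma:job}
Let $e\geq0$ be an integer. The targets of a job on $I$ with multiplicity at most $B^e$ can be informed in $c_eD(I)$ rounds, where $c_e=O((g+1)^e\log(mS))$.
\end{lemma}

\begin{proof}
We use induction on $e$.

\emph{The case $e=0$.} We first inform the bodies, treating the indices $j\in I$ in increasing order. The body edges of index $j$ that leave a given vertex all belong to one forest. In $2\lambda$ rounds, every informed vertex calls along all these edges. The other edges of index $j$ in a body lie inside one cell. By Lemma~\ref{lemma:cells}(b), we can serve them in $\lambda$ more rounds by replaying the original calls along the body edges of every cell. No vertex calls for two forests, so these replays do not conflict.

Now the ends of all trails start at informed vertices. In one forest, the edges of one index lead from a given vertex into at most $2\lambda$ cells, each with at most $\lambda^2$ vertices. Since targets are distinct, the ends have congestion $O(mS\lambda^3)$. Lemma~\ref{lemma:congestion} informs the targets, and $c_0=O(\log(mS))$.

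\emph{Heavy vertices.} Let $e\geq1$. Call a pair \emph{heavy} if more than $B^{e-1}$ forests use it in the given job. Call an uninformed vertex $v$ heavy if it belongs to a heavy pair, and let $j(v)$ be the least $j$ for which $(v,j)$ is heavy. These notions stay fixed for the rest of the proof. We first inform all heavy vertices.

Fix a heavy vertex $v$. For each forest that uses $(v,j(v))$, take a trail that witnesses this. Let $u$ be the last vertex before $v$ on this trail whose outgoing edge has an index $j<j(v)$ with $(u,j)$ heavy. If there is no such vertex, let $u$ be the first vertex of the trail. We call the part from $u$ to $v$ a \emph{segment} of $v$. All its edges are body edges of the given job and have index at most $j(v)$.

The \emph{type} of the segment is the smallest dyadic interval that contains $j(v)$ and the index of its first edge. There are at most $g$ possible types. So $v$ has at least $B^{e-1}/g$ segments of some type $J(v)\subseteq I$, and they come from distinct forests.

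We process the dyadic intervals $J\subseteq I$ in increasing order of their midpoints. When we reach $J$, we inform all heavy vertices $v$ with $J(v)=J$. For this we take one segment of type $J$ for each such $v$. We check that these segments form a job on $J$.

\emph{All segments of type $J$ start at informed vertices.} Consider a segment from $u$ to $v$ whose first edge has index $j$. If $u$ was not informed at the outset, then $u$ is heavy and $j(u)\leq j<j(v)$. So $j$ lies in the lower half of $J$. On the other hand, $J(u)$ is either $\{j(u)\}$ or has $j(u)$ in its upper half. The midpoint of $J(u)$ is thus at most $j(u)$, which is less than the midpoint of $J$. Hence $u$ has already been informed.

\emph{The targets are $D(J)$-feasible.} For each target, use the uniform distribution over its segments of type $J$. Let $c(u,w)$ be $g/B^{e-1}$ times the number of forests in which $(u,w)$ is a body edge of the given job with index in $J$. Each of the distributions traverses $(u,w)$ with probability at most $c(u,w)$. The multiplicity bound and Lemma~\ref{lemma:cells}(a) give
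\[
\sum_wc(u,w)\leq\frac{g}{B^{e-1}}\cdot|J|\cdot B^e\cdot2\lambda=D(J).
\]

\emph{Serving the job on $J$.} Regard a segment of $v$ as a trail. Its body edges have a smaller index than its last edge, hence an index less than $j(v)$. By the choice of its first vertex, only its first edge can be a body edge that uses a heavy pair. After we apply Lemma~\ref{lemma:first-edge}, the job therefore has multiplicity at most $B^{e-1}$, and we finish it by induction.

\emph{Serving the given job.} Once all heavy vertices are informed, we trim the given job. Every edge other than the first edge of a trail now leaves an uninformed vertex, which is not heavy. Lemma~\ref{lemma:first-edge} again lowers the multiplicity to at most $B^{e-1}$, and we finish by induction.

Since $\sum_{J\subseteq I}D(J)\leq gD(I)$, we obtain $c_e\leq(g+1)\big(c_{e-1}+O(\log(mS))\big)$. This gives the stated bound.
\end{proof}

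\begin{proof}[Proof of Theorem~\ref{thm:merge}]
For each terminal outside $A$ that is informed by some schedule, take the path to it from its root in the forest of that schedule. We have $r\in A$ and $D(\{1,\dots,S\})\geq X\geq\opt$, so these trails form a job on $\{1,\dots,S\}$. Its multiplicity is at most $m\leq B^e$, where $e=\ceil{\log_Bm}=O(\sqrt{\log L/\log\log L})$. Since $g=O(\log L)$, Lemma~\ref{lemma:job} gives a schedule of length
\[
O\big((g+1)^e\log(mS)\cdot gB\lambda S\big)=2^{O(\sqrt{\log L\log\log L})}\cdot X .
\]
The intervals at depth $d$ of the recursion have total size at most $(g+1)^dS$. So there are $L^{O(1)}$ recursive calls, and each does expected polynomial work.
\end{proof}

\appendix
\section{Omitted Proofs}
\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lemma:congestion}]
Let $t=\ceil{\log_DC}$ and $Y_1=Y\setminus A$. For $i=1,\dots,t$ we pack trees as follows, starting with $U_i=A$. Suppose some $u\in Y_i\setminus U_i$ has at least $D$ vertices of $Y_i$, itself included, within distance $2D$ in $G-U_i$. Choose $D$ of them, including $u$, as \emph{members}, and add to $U_i$ a shortest-path tree of $G-U_i$ from $u$ to the members. Call $u$ the \emph{leader} of this tree. Repeat until there is no such $u$, and let $Y_{i+1}$ be the set of leaders.

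The trees of stage $i$ are disjoint. Each has at most $D$ leaves and diameter at most $4D$. By Fact~\ref{fact:lmr}, all of them that contain an informed vertex can be fully informed in $O(D)$ rounds.

We next show that once $U_i$ is informed, $O(D)$ more rounds suffice to inform $Y_i$. Let $N$ be a maximal subset of $Y_i\setminus U_i$ with pairwise distances greater than $2D$ in $G-U_i$. The balls of radius $D$ around the vertices of $N$ in $G-U_i$ are disjoint. Each path in the distribution of $y\in N$ has a last vertex $u$ in $U_i$, and its next vertex lies in the ball of $y$. This assigns each $y\in N$ fractionally to vertices of $U_i$ adjacent to its ball. Because the balls are disjoint, each $u$ receives at most $\sum_vc(u,v)\leq D$ in total.

By the integrality of bipartite matching, we can compute an integral assignment with the same bound, without knowing $c$. It gives paths from $U_i$ to $N$ of length at most $D+1$ and congestion at most $D$. Next take a breadth-first forest of $G-U_i$ rooted at $N$. It reaches all of $Y_i\setminus U_i$ within depth $2D$. Since the packing has stopped, each of its trees contains fewer than $D$ vertices of $Y_i$. Two applications of Fact~\ref{fact:lmr} now inform $Y_i$.

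Thus, once $Y_{t+1}$ is informed, we can inform $Y_t,\dots,Y_1$ in this order in $O(tD)$ rounds. It remains to inform $Y_{t+1}$. Replacing leaders by the members of their trees, from stage $t$ down to stage $1$, associates with each vertex of $Y_{t+1}$ a set of $D^t\geq C$ vertices of $Y_1$. These sets are disjoint. For each set, take the uniform distribution over the given paths to its vertices. The expected number of paths through any vertex is at most $1$, so Facts~\ref{fact:round} and~\ref{fact:lmr} inform one vertex of each set in $O(D)$ rounds. From these vertices, the trees of stages $1,\dots,t$ carry the message to $Y_{t+1}$ in $O(tD)$ rounds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:cover}]
Start with $R=C$. While $R$ is not empty, pick $v\in R$, and let $R_i$ be the set of points of $R$ within distance $id$ of $v$. Choose an integer $0\leq i<\gamma/4$ with $|R_{i+1}|^2\leq2|C||R_i|$. Add $R_{i+1}$ to $\mathcal C$ and remove $R_i$ from $R$.

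Such an $i$ exists. Otherwise the numbers $a_i=|R_i|/(2|C|)$ satisfy $a_{i+1}>\sqrt{a_i}$ for all $i<\gamma/4$. Since $a_0\geq1/(2n)$ and $2^{\gamma/4}\geq\log2n$, this gives $a_{\gamma/4}>1/2$, which is impossible.

Each set of $\mathcal C$ has diameter at most $\gamma d/2$. The removed sets are disjoint, so $\sum_{C'\in\mathcal C}|C'|^2\leq2|C|^2$. Finally, take a non-empty subset of diameter at most $d$, and consider the first iteration that removes one of its points. At that time the whole subset lies in $R$, and hence in $R_{i+1}$.
\end{proof}

\end{document}
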